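\documentclass[12pt,twoside,leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[english]{babel}
\usepackage{times}
\usepackage[T1]{fontenc}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{recall}[proposition]{Recall}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
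\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\title[Motivic Hopf algebroids and the standard conjectures]{Motivic Hopf algebroids, the standard conjectures and Chow motives over a base}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that if homological and numerical equivalence differ over a perfect field of any characteristic, then some Weil cohomology theory has a non-classical motivic Hopf algebroid. Hence an extension of Ayoub's classicality conjecture implies the standard conjectures of Lefschetz and K\"unneth type. A periodic form of it, together with Schur-finiteness, implies the conjectures of Voevodsky, of Kimura-O'Sullivan and, over $\CC$, of Corti-Hanamura. The main tool is a Hilbert-Mumford alternative for tensor functors with values in super vector spaces.
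\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Corti and Hanamura defined the category $CHM(S)$ of Chow motives over a base in \cite{CH} in order to explain the decomposition theorem of \cite{BBD} by algebraic cycles. They conjectured that the motive of a projective morphism with smooth source is a direct sum of motives which realize to shifted intersection complexes. They proved this assuming Grothendieck's standard conjectures and the conjectures of Bloch-Beilinson-Murre. Jin showed in \cite{Jin} that $CHM(S)$ is the heart of the weight structure of Bondarko and H\'ebert (\cite{Bon2}, \cite{Heb}) on the Beilinson motives of \cite{CD}, so that the question can be studied inside a category of mixed motives.

The assumptions of Corti and Hanamura assert that certain cycles exist. The theory of mixed motives also has conjectures which only assert that something vanishes, and two of them are put forward by Ayoub in \cite{Ayo3}. One is the conservativity of the Betti realization. The other is \emph{classicality}: the motivic Hopf algebra of \cite{Ayo2}, which is a complex by construction, should have homology in degree zero only. The purpose of this article is to show that a vanishing statement of the second kind forces the missing cycles to exist.

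Let $k$ be a perfect field. In \cite{Ayo4}, Ayoub attaches a motivic Hopf algebroid to every Weil cohomology theory over $k$, with coefficients in any commutative ring spectrum. We recall the construction in Section~\ref{sec_mixed}. Let $H$ be a Weil cohomology in the usual sense, for instance $\ell$-adic cohomology. We say that a theory is \emph{bounded by $H$} if its $n$-th cohomology module on each smooth projective variety $X$ is free of rank at most $\dim H^n(X)$. Our main result is unconditional:

\begin{theorem}
\label{intro_main}
(see Theorem~\ref{main_thm})
Suppose that some numerically trivial cycle on a smooth projective $k$-variety has a non-zero class in $H$. Then there is a Weil cohomology theory bounded by $H$, with coefficients in an ordinary local $\QQ$-algebra, whose motivic Hopf algebroid has non-zero homology in an odd degree.
\end{theorem}

To state the consequences we name two hypotheses.
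\begin{itemize}
\item[$(Cl_H)$] Every Weil cohomology theory bounded by $H$, with coefficients in an ordinary local $\QQ$-algebra, has a classical motivic Hopf algebroid.
\item[$(Ev)$] For every Weil cohomology theory with coefficients in $R[u^{\pm1}]$, where $R$ is an ordinary local $\QQ$-algebra and $u$ has degree $2$, the motivic Hopf algebroid has no homology in odd degrees.
\end{itemize}
The first extends Ayoub's conjecture from one theory to all theories bounded by it, and the second is its periodic analogue. By Theorem~\ref{intro_main}, $(Cl_H)$ implies that homological and numerical equivalence agree. If $H$ is Betti or $\ell$-adic cohomology, it therefore implies the standard conjectures of Lefschetz and K\"unneth type. The second hypothesis reaches rational equivalence:

\begin{theorem}
(see Theorems~\ref{thm_nil} and~\ref{thm_CH})
Assume $(Ev)$, and assume that every Chow motive over $k$ is killed by a Schur functor. Then numerically trivial cycles are smash-nilpotent and all Chow motives are finite-dimensional. If $k=\CC$, the decomposition theorem lifts to $CHM(S)$ for every quasi-projective variety $S$.
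\end{theorem}

Schur-finiteness is an immediate consequence of conservativity. We stress that we prove neither $(Cl_H)$ nor $(Ev)$, so the standard conjectures and the conjecture of Corti-Hanamura remain open. Also, our method does not show that classicality for Betti cohomology alone would be enough.

The closest earlier results are the following. Beilinson deduced the standard conjectures in characteristic zero from the existence of the motivic $t$-structure, and also from a conjecture of Suslin (\cite{Bei}). Theorem~\ref{intro_main} uses no $t$-structure and no positivity, and is valid in every characteristic. Bondarko deduced from conservativity that numerical motives are finite-dimensional (\cite{Bon3}).

The proof is by invariant theory. A finite list of cycles on powers of $X$ gives a tensor $y$ on the super vector space $V=H^*(X)$. If the orbit of $y$ is not closed, the cohomology theory degenerates along a one-parameter subgroup. If it is closed and $V$ is purely even, every tensor fixed by the stabilizer of $y$ is a polynomial in $y$, and is therefore algebraic. This point of view on tensor categories is that of O'Sullivan (\cite{OS1}, see also \cite{Mei}). It also applies when the projector onto even cohomology is known to be algebraic.

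Without that projector one has to use the supergroup $GL(V)$, whose invariants do not lift along surjections. O'Sullivan showed in \cite{OS2} that his description survives after adjoining fractions. The new step here is to remove the denominators. For a closed orbit, an invariant morphism becomes algebraic after tensoring with the identity of a projective $GL(V)$-module $\Pi$. Applying this to an endomorphism of $\Pi$ itself allows us to cancel $\Pi$, unless the stabilizer has odd elements. The outcome is the following:

\begin{theorem}
(see Theorem~\ref{alternative})
Let $f:\one\to N$ be a morphism without retraction in a rigid tensor category, and suppose that a tensor functor to graded vector spaces does not kill $f$. Then either some such functor has an odd derivation which is non-zero on $N$, or there is such a functor over a valuation ring which kills $f$ on the special fiber but not on the generic fiber.
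\end{theorem}

In both cases the weight complex functor produces an operation of odd degree on a realization of mixed motives. In the second case it is a Bockstein operation. Such an operation is incompatible with classicality.

\medskip
\noindent
The plan is as follows.

Section~\ref{sec_tensor} is about abstract tensor categories. We treat closed orbits first, then prove the alternative for finitely generated categories, and pass to the general case by an ultraproduct.

In Section~\ref{sec_motives} we apply this to motives. Besides the theorems above, we obtain a criterion for the Lefschetz standard conjecture on a single variety (Corollary~\ref{certificate}).

The last section contains the proofs of three lemmas on supergroups which are used in Section~\ref{sec_tensor}.

\section{Realizations of tensor categories}
\label{sec_tensor}

In this section $E$ is an algebraically closed field of characteristic zero, and $I$ is one of the groups $\ZZ$ and $\ZZ/2$. Lemmas~\ref{closed_orbit}, \ref{anisotropic} and~\ref{existence} are proved in Section~\ref{sec_lemmas}.

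\smallskip
\noindent
\textbf{Convention.}\ A \emph{tensor category} is an essentially small, pseudo-abelian, $E$-linear, rigid symmetric monoidal category with $\End(\one)=E$. It need not be abelian. Graded modules carry the Koszul symmetry, so all traces are supertraces.

\subsection{Realizations and covariants}\

\begin{definition}
Let $\cC$ be a tensor category and $R$ a local $E$-algebra.
\begin{enumerate}
\item A \textbf{realization} of $\cC$ over $R$ is an $E$-linear tensor functor $\omega$ from $\cC$ to the category of $I$-graded free $R$-modules of finite rank and maps of degree zero.
\item A realization $\omega'$ is \textbf{bounded by} $\omega$ if the rank of $\omega'(P)^n$ is at most that of $\omega(P)^n$ for all $P\in\cC$ and $n\in I$.
\item An \textbf{odd derivation} of $\omega$ is a natural family of endomorphisms $d_P$ of $\omega(P)$, homogeneous of a fixed odd degree, such that $d_{P\otimes Q}=d_P\otimes1+1\otimes d_Q$ with the usual sign rule.
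\end{enumerate}
\end{definition}

A \emph{tensor space} of an object $M$ is a finite direct sum of objects $M^{\otimes a}\otimes (M^\vee)^{\otimes b}$. We write $U(M)$, $W(M)$ for tensor spaces. Let $\cF$ be the free tensor category on one object of dimension $\dim M$. Its morphisms between tensor spaces are the linear combinations of maps built from permutations, evaluations and coevaluations. Given $x:\one\to W(M)$ and a finite family $\Phi=(\Phi_n:W^{\otimes n}\to U)$ of morphisms of $\cF$, put
$$
\Phi(x)=\sum_n\Phi_n\circ x^{\otimes n}:\one\to U(M).
$$

\begin{definition}
A tensor category is \textbf{generated by} $(M,x)$ if each of its objects is a summand of a tensor space of $M$, and each morphism $\one\to U(M)$ has the form $\Phi(x)$.
\end{definition}

Let $V=V_0\oplus V_1$ be a super vector space of dimension $p|q$. We write $\GG$ for the supergroup $GL(V)$, $\GG_0=GL(V_0)\times GL(V_1)$ for its even part and $\epsilon\in\GG_0$ for the parity operator. For a closed subgroup $G$ of $\GG$ containing $\epsilon$, let $\Rep(G)$ be the category of finite-dimensional representations on which $\epsilon$ acts by parity. The even part of $G$ is $G_0$, and its Lie superalgebra is $\fg=\fg_0\oplus\fg_1$.

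\begin{recall}
\label{recall_GL}
Let $\cF$ be free on an object of integer dimension $\delta$, and let $p-q=\delta$.
\begin{enumerate}
\item
\label{FFT}
(\cite{Ser}, \cite{BR}) The functor $\cF\to\Rep(\GG)$ defined by $V$ is full.
\item
\label{hook}
(\cite{BR}) The Schur functor $S_\lambda$ kills $V$ if and only if the diagram of $\lambda$ has a box in row $p+1$ and column $q+1$.
\item
\label{projective}
(\cite{Kac}, \cite{BR}) Let $\lambda$ be the rectangle with $p$ rows and $q$ columns. The non-zero module $\Pi=S_\lambda V$ is typical, hence projective in $\Rep(\GG)$. Consequently the functor $(\Pi\otimes\Pi^\vee\otimes-)^{\GG}$ is exact on rational $\GG$-modules.
\item
\label{ideals}
(\cite[Section 5]{OS2}, \cite{Cou}) Every non-zero proper tensor ideal of $\cF$ is the kernel of the functor in (\ref{FFT}) for some $p|q$ with $p-q=\delta$.
\end{enumerate}
\end{recall}

Write $\cO(W)$ for the symmetric superalgebra of $W(V)^\vee$. A \emph{covariant} of type $U$ is an element of $(\cO(W)\otimes U(V))^{\GG}$. By Recall~\ref{recall_GL}~(\ref{FFT}), every covariant has the form $y\mapsto\Phi(y)$.

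\subsection{Closed orbits}\

Let $\cT$ be generated by $(M,x)$ and let $\omega$ be a realization of $\cT$ over $E$. Put $V=\omega(M)$, viewed as a super vector space, and $y=\omega(x)$. Thus $y$ is an even vector of $W(V)$. We say that a linear map $\omega(P)\to\omega(Q)$ \emph{comes from $\cT$} if it is the image of a morphism $P\to Q$. Note that $\Pi$ is the image of the object $S_\lambda M$.

\begin{lemma}
\label{closed_orbit}
Suppose that the orbit $\GG_0y$ is closed. Then there is a closed subgroup $G$ of $\GG$ fixing $y$, such that
\begin{enumerate}
\item the group $G_0$ is the stabilizer of $y$ in $\GG_0$, and is reductive;
\item for all $P,Q\in\cT$ and every morphism $r:\omega(P)\to\omega(Q)$ in $\Rep(G)$, the map $\id_\Pi\otimes r$ comes from $\cT$.
\end{enumerate}
\end{lemma}

Here $\omega$ is regarded as a functor to $\Rep(G)$, which makes sense because $G$ fixes $y$. If $pq\neq0$, then $\Pi$ has superdimension zero, so a partial trace does not recover $r$ from $\id_\Pi\otimes r$. The next proposition gets around this.

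\begin{proposition}
\label{fullness}
In the situation of Lemma~\ref{closed_orbit}, suppose that $\Pi$ has an endomorphism $\gamma$ in $\Rep(G)$ with non-zero trace. Then $\omega:\cT\to\Rep(G)$ is full.
\end{proposition}

\proof
By Lemma~\ref{closed_orbit}, $\id_\Pi\otimes\gamma$ comes from $\cT$. So does its conjugate $\gamma\otimes\id_\Pi$ by the symmetry, and therefore so does their product $\gamma\otimes\gamma$. Let $r:\omega(P)\to\omega(Q)$ be a morphism in $\Rep(G)$. Then
$$
\gamma\otimes\gamma\otimes r=(\gamma\otimes\gamma\otimes\id)\circ(\id_\Pi\otimes\id_\Pi\otimes r)
$$
comes from $\cT$. Its partial trace over the first two factors is $\tr(\gamma)^2\,r$, and it also comes from $\cT$.
\endproof

The assumption of Proposition~\ref{fullness} holds when $\Rep(G)$ is semisimple, since the trace map $\Pi\otimes\Pi^\vee\to\one$ then has a section. In the $\ZZ$-graded case we will use the following test for semisimplicity.

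\begin{lemma}
\label{anisotropic}
Let $G$ be a closed subgroup of $\GG$ with $G_0$ reductive, and let $\tau$ be a cocharacter of $G_0$ with $\tau(-1)=\epsilon$. Suppose that $[d,d]\neq0$ for every non-zero eigenvector $d\in\fg_1$ of $\tau$. Then $\fg$ is the product of a reductive Lie algebra and of algebras $\mathfrak{osp}(1|2n)$, and $\Rep(G)$ is semisimple.
\end{lemma}

\subsection{Derivations and degenerations}\

\begin{theorem}
\label{alternative}
Let $\cC$ be a tensor category and $\omega$ a realization of $\cC$ over $E$. Let $f:\one\to N$ be a morphism which has no retraction, such that $\omega(f)\neq0$. Then $\cC$ has a realization $\omega'$ bounded by $\omega$, over a ring $R$, of one of the following two kinds:
\begin{enumerate}
\item[(a)] $R$ is a field, and $\omega'$ has an odd derivation $d$ with $d_N\neq0$;
\item[(b)] $R$ is a valuation ring, and $\omega'(f)$ is non-zero but vanishes modulo the maximal ideal.
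\end{enumerate}
\end{theorem}

We begin with the finitely generated case.

\begin{proposition}
\label{finite_alternative}
Theorem~\ref{alternative} holds for a category $\cT$ generated by a pair $(M,x)$.
\end{proposition}

\proof
Consider all realizations of $\cT$ over $E$ which are bounded by $\omega$ and do not kill $f$. Replace $\omega$ by one of them for which the total dimension of $V=\omega(M)$ is least and, subject to this, for which the orbit $\GG_0y$ of $y=\omega(x)$ has least dimension. If $I=\ZZ$, let $\tau$ be the cocharacter of $\GG_0$ given by the grading of $V$. It fixes $y$, and $\tau(-1)=\epsilon$.

Suppose first that the orbit is not closed. By the Hilbert-Mumford theorem there is a cocharacter $\mu$ of $\GG_0$ such that $\mu(s)y$ has a limit $y_0$ outside the orbit when $s\to0$. If $I=\ZZ$, we may choose $\mu$ commuting with $\tau$ (\cite[Corollary 4.5]{Kem}). For a morphism $g=\Phi(x)$, the vector
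$$
\mu(s)\,\omega(g)=\Phi(\mu(s)y)
$$
is polynomial in $s$ and has degree zero. Hence $g\mapsto\mu(s)\omega(g)$ defines a realization $\omega'$ over $E[s]_{(s)}$, first on tensor spaces and then on their summands. It becomes isomorphic to $\omega$ over $E(s)$, so it has the same ranks as $\omega$ and does not kill $f$. Its reduction modulo $s$ sends $x$ to $y_0$, whose orbit has smaller dimension. By minimality this reduction kills $f$, and we are in case (b).

Suppose now that the orbit is closed, and let $G$ be as in Lemma~\ref{closed_orbit}. The space $\fg_1$ is spanned by homogeneous elements of odd degree, and these are odd derivations of $\omega$. If one of them is non-zero on $\omega(N)$, we are in case (a). We assume that $\fg_1$ acts by zero on $\omega(N)$ and derive a contradiction. As $G_0$ is reductive, $\omega(f)$ has a $G_0$-equivariant retraction $r$. This map commutes with $\fg_1$, so it is a morphism in $\Rep(G)$.

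We claim that $\Pi$ has an endomorphism of non-zero trace in $\Rep(G)$.
\begin{itemize}
\item Let $I=\ZZ$. Suppose that $d\in\fg_1$ is non-zero and homogeneous with $[d,d]=0$. Following \cite{DS}, send each $P\in\cT$ to the cohomology of $d$ on $\omega(P)$. By the K\"unneth formula this is a realization bounded by $\omega$. It does not kill $f$, because of $r$, and it gives $M$ a smaller dimension, because $d\neq0$ on $V$. This contradicts minimality. Hence Lemma~\ref{anisotropic} applies, $\Rep(G)$ is semisimple, and the claim follows.

\item Let $I=\ZZ/2$. The quotient of $\Rep(G)$ by its negligible morphisms is semisimple and its objects are Schur-finite. So it has a tensor functor to super vector spaces over $E$ (\cite{AK}, \cite[Th\'eor\`eme 0.6]{Del2}; see \cite[Theorem 3.2]{Hei}). Composing with $\omega$ gives a realization $\omega''$ of $\cT$ which does not kill $f$, again because of $r$. A Schur functor killing $\omega(P)$ kills $\omega''(P)$, so $\omega''$ is bounded by $\omega$ by Recall~\ref{recall_GL}~(\ref{hook}). By minimality $\omega''(M)$ has dimension $p|q$. Therefore $\omega''(S_\lambda M)\neq0$. So $\id_\Pi$ is not negligible in $\Rep(G)$, which is the claim.
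\end{itemize}

By Proposition~\ref{fullness} we have $r=\omega(\tilde r)$ for some $\tilde r:N\to\one$. The scalar $\tilde r\circ f\in\End(\one)=E$ equals $1$. Thus $f$ has a retraction, contrary to the hypothesis.
\endproof

\begin{remark}
\label{limit}
Every tensor category $\cC$ is a filtered colimit of finitely generated ones. Indeed, let an index $i$ consist of a finite set of objects of $\cC$ and a finite set of morphisms from $\one$ to tensor words in these objects and their duals. Consider the category whose objects are the formal words and whose morphisms are those generated in $\cC$ by the chosen ones, and let $\cC_i$ be its additive pseudo-abelian hull. It is generated by a pair $(M,x)$: take for $M$ the sum of the chosen objects, and for $x$ the list of the chosen morphisms and of the projectors of this sum.

Fix an ultrafilter on the set of indices which contains all the sets $\{j\mid j\geqslant i\}$. Suppose given realizations $\omega_i$ of $\cC_i$ over local rings $R_i$ for all large $i$. Suppose that for each object $P$ the graded rank of $\omega_i(P)$ takes finitely many values. Then the ultraproduct of the $\omega_i$ is a realization of $\cC$ over the ultraproduct of the $R_i$.
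\end{remark}

\noindent
\textit{Proof of Theorem~\ref{alternative}.}
Apply Proposition~\ref{finite_alternative} to each $\cC_i$ containing $f$. One of the two cases occurs for a set of indices in the ultrafilter. The resulting realizations are bounded by $\omega$, so Remark~\ref{limit} gives a realization $\omega'$ of $\cC$ bounded by $\omega$.

In case (a), each derivation is non-zero on the fixed object $N$. Their degrees therefore lie in a finite set, and their ultraproduct is an odd derivation which is non-zero on $N$. In case (b), an ultraproduct of valuation rings is a valuation ring, and the two conditions on $f$ pass to it.
\endproof

In order to study rational equivalence we also need a source of realizations. Recall that $f$ is \emph{smash-nilpotent} if $f^{\otimes n}=0$ for some $n$. The next lemma is close to results of \cite{OS2}, and we include a direct proof.

\begin{lemma}
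\label{existence}
Let $\cC$ be a tensor category whose objects are Schur-finite and of integer dimension. If $f:\one\to N$ is not smash-nilpotent, then $\cC$ has a $\ZZ/2$-graded realization over an algebraically closed extension of $E$ which does not kill $f$.
\end{lemma}

\section{Weil cohomologies and Chow motives}
\label{sec_motives}

In this section $k$ is a perfect field, and motives and cycles have rational coefficients. We write $DM(S)$ for the $\infty$-category of Beilinson motives over $S$, $DM_c(S)$ for its constructible part, and $Chow(S)$ for the heart of the weight structure. For $a:X\to\mathrm{Spec}\,k$ smooth and projective, put $h(X)=a_*\one_X$.

A cycle of codimension $c$ on $X$ is a morphism $f:\one\to h(X)(c)[2c]$. It has a retraction if and only if it is not numerically trivial, and this remains true after extending the coefficients. A Weil cohomology $H$ with coefficients in a field of characteristic zero is a $\ZZ$-graded realization of $Chow(k)$ sending $h(X)$ to $H^*(X)$ (\cite[4.2.5]{And}). When applying Section~\ref{sec_tensor}, we tacitly extend the coefficients to an algebraically closed field.

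\subsection{Operations on realizations of mixed motives}\
\label{sec_mixed}

Let $A$ be a commutative ring spectrum over $\QQ$. A \emph{Weil cohomology theory} with coefficients in $A$, in the sense of \cite{Ayo4}, amounts to a symmetric monoidal functor
$$
\rho:DM(k)\to\Mod_A
$$
which preserves colimits. The $n$-th cohomology of a smooth projective variety $X$ is $\pi_{-n}\rho(h(X))$. Let $\rho_*$ be the right adjoint of $\rho$ and put $\Gamma=\rho_*A$. The category $DM(k)$ is generated by compact dualizable objects, so the projection formula
\begin{equation}
\label{projection}
\Gamma\otimes M\simeq\rho_*\rho(M)
\end{equation}
holds for all $M$. The \emph{motivic Hopf algebroid} of $\rho$ has underlying algebra
$$
\cH(\rho)=\rho(\Gamma),\qquad \pi_n\cH(\rho)=\Hom(\one[n],\Gamma\otimes\Gamma).
$$
It is \emph{classical} if these groups vanish for $n\neq0$.

\begin{lemma}
\label{no_operation}
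Suppose that $\pi_n\cH(\rho)=0$ for all odd $n$. Let $\theta$ be a natural additive endomorphism of odd degree of the functor $\pi_*\rho$ on the homotopy category of $DM_c(k)$. Then $\theta_M=0$ whenever $\pi_*\rho(M)$ is free of finite rank over $\pi_*A$.
\end{lemma}

\proof
For any $M'\in DM(k)$, the group $\pi_*\rho(M')$ is the colimit of the groups $\pi_*\rho(M)$ over the maps $M\to M'$ with $M$ compact. So $\theta$ extends naturally to all of $DM(k)$. The group $\pi_*\rho(\Gamma[n])$ is concentrated in degrees of a single parity. Hence $\theta$ vanishes on $\Gamma[n]$, and on finite sums of such objects.

If $\pi_*\rho(M)$ is free of finite rank, then $\rho(M)$ is a finite sum of shifts of $A$. By \eqref{projection}, $\Gamma\otimes M$ is a finite sum of shifts of $\Gamma$. The unit map $M\to\rho_*\rho(M)$ becomes split injective after applying $\rho$, and therefore $\theta_M=0$.
\endproof

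Now let $\omega$ be a realization of $Chow(k)$ over a local $\QQ$-algebra $R$. Put $A=R$ if $I=\ZZ$, and $A=R[u^{\pm1}]$ if $I=\ZZ/2$. In both cases $I$-graded complexes of $R$-modules are the same as differential graded $A$-modules.

Bondarko's weight complex functor $t:DM_c(k)\to K^b(Chow(k))$ of \cite{Bon1} is an exact symmetric monoidal functor of $\infty$-categories (\cite{Sos}, \cite{Aok}). Applying $\omega$ term by term and taking the total complex is symmetric monoidal, and preserves cones and homotopy equivalences. Composing the two and extending by colimits, we obtain a Weil cohomology theory $\rho_\omega$ with coefficients in $A$, such that
$$
\rho_\omega(M)=\mathrm{Tot}\,\omega(t(M))\quad\text{for }M\in DM_c(k).
$$

\begin{proposition}
\label{odd_homology}
Let $\omega$ be a realization of $Chow(k)$ over a field which does not kill some numerically trivial cycle. Then there is a realization $\bar\omega$ over a local $\QQ$-algebra, bounded by $\omega$, such that $\cH(\rho_{\bar\omega})$ has non-zero homology in an odd degree.
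\end{proposition}

\proof
Let $f:\one\to N$ be the cycle, and let $\omega'$ and $R$ be given by Theorem~\ref{alternative}.

In case (a), take $\bar\omega=\omega'$. The derivation $d$ commutes with all morphisms of Chow motives. It therefore acts on the cohomology of $\omega'(t(M))$, naturally in $M\in DM_c(k)$. This operation has odd degree and is non-zero on $N$, whose cohomology is free. We conclude by Lemma~\ref{no_operation}.

In case (b), write $\omega'(f)=av$, where $a$ is a non-zero element of the maximal ideal and $v\in\omega'(N)$ is part of a basis. Let $\bar\omega$ be the reduction of $\omega'$ modulo $a$. The complexes $\mathrm{Tot}\,\omega'(t(M))$ consist of free $R$-modules. Hence the exact sequence
$$
0\to R/a\overset{a}{\to}R/a^2\to R/a\to0
$$
defines a natural Bockstein operation of odd degree on $\pi_*\rho_{\bar\omega}$. Let $M$ be the cone of $f$. Its weight complex is $f:\one\to N$, and $\bar\omega(f)=0$, so $\pi_*\rho_{\bar\omega}(M)$ is free. The Bockstein sends the generator of $\bar\omega(\one)$ to the class of $\pm v$, which is not zero. We conclude again by Lemma~\ref{no_operation}.
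\endproof

\subsection{The standard conjectures}\

\begin{theorem}
\label{main_thm}
Let $H$ be a Weil cohomology over $k$. If $H$-homological and numerical equivalence differ, there is a Weil cohomology theory $\rho$ bounded by $H$, with coefficients in an ordinary local $\QQ$-algebra, such that $\pi_n\cH(\rho)\neq0$ for some odd $n$.
\end{theorem}

\proof
This is Proposition~\ref{odd_homology} with $I=\ZZ$ and $\omega=H$.
\endproof

\begin{corollary}
\label{cor_standard}
Each of the hypotheses $(Cl_H)$ and $(Ev)$ implies that $H$-homological and numerical equivalence agree. If $H$ is Betti or $\ell$-adic cohomology, each implies the standard conjectures of Lefschetz and K\"unneth type.
\end{corollary}

\proof
For $(Cl_H)$ use Theorem~\ref{main_thm}. For $(Ev)$, reduce the grading of $H$ modulo $2$ and use Proposition~\ref{odd_homology}. The second assertion follows from the first and the hard Lefschetz theorem (\cite{Kle}, \cite[5.4]{And}).
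\endproof

The results on closed orbits also give a criterion for one variety at a time. Let $X$ be a smooth projective complex variety and $\LL=\one(-1)[-2]$. Let $L:h(X)\otimes\LL\to h(X)$ be the product with an ample class. Put $M=h(X)\oplus\LL$, and let $V$ be its Betti realization with complex coefficients.

\begin{corollary}
\label{certificate}
The Lefschetz standard conjecture holds for $X$ if and only if there is a finite list $x$ of morphisms from $\one$ to tensor spaces of $M$, containing $L$ and the projector onto $\LL$, whose class $y$ has the two following properties:
\begin{enumerate}
\item the orbit $\GG_0y$ is closed;
\item no non-zero endomorphism of $V$ which is homogeneous of odd degree and of square zero annihilates $y$.
\end{enumerate}
\end{corollary}

\proof
Assume the two properties, and let $G$ be as in Lemma~\ref{closed_orbit}. By Lemma~\ref{anisotropic} and Proposition~\ref{fullness}, every $G$-equivariant map between tensor spaces of $V$ is a complex linear combination of algebraic correspondences.

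The group $G$ preserves the monodromy filtration of $L$ on $H^*(X)$. By hard Lefschetz this is the filtration by the subspaces $H^{\geqslant n}(X)$. Each factor $\mathfrak{osp}(1|2n)$ of $\fg$ is simple and has non-zero elements of negative degree. These act by zero on $H^*(X)$, and hence so does the whole factor. The image of $G_0$ in $GL(H^*(X))$ is reductive, contains the grading cocharacter, and lies in the parabolic subgroup which this cocharacter defines. It thus lies in a Levi subgroup containing the cocharacter, so it preserves the grading.

It follows that the inverses of the Lefschetz isomorphisms, extended by zero, are $G$-equivariant. They are rational classes in the complex span of algebraic classes, so they are algebraic.

Conversely, assume the conjecture. Complete the list with the K\"unneth projectors and the operator which forms an $\mathfrak{sl}_2$-triple with $L$. No non-zero odd endomorphism commutes with all the projectors. A point in the closure of the orbit is a representation of $\mathfrak{sl}_2$ with the same weight multiplicities, so it belongs to the orbit.
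\endproof

\subsection{Nilpotence and finite-dimensionality}\

\begin{theorem}
\label{thm_nil}
Assume $(Ev)$. The following statements are equivalent:
\begin{enumerate}
\item every Chow motive over $k$ is Schur-finite;
\item every Chow motive over $k$ is finite-dimensional (Kimura-O'Sullivan, \cite{Kim});
\item every numerically trivial cycle over $k$ is smash-nilpotent (Voevodsky, \cite{Voe}).
\end{enumerate}
If $k\subset\CC$, they are also equivalent to the conservativity of the Betti realization on $DM_c(k)$.
\end{theorem}

\proof
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are known (\cite[12.1]{And}). Assume (1), and let $f$ be a numerically trivial cycle which is not smash-nilpotent. Lemma~\ref{existence} gives a $\ZZ/2$-graded realization which does not kill $f$. Then Proposition~\ref{odd_homology} contradicts $(Ev)$. This proves (3).

Let $k\subset\CC$. Conservativity implies (1) by Recall~\ref{recall_GL}~(\ref{hook}). Conversely assume (3), and let $M\in DM_c(k)$ have zero Betti realization. The weight spectral sequence degenerates at $E_2$, so the realization of $t(M)$ is acyclic. Homological motives are numerical motives, hence semisimple (\cite{Jan}), and so $t(M)$ is contractible modulo numerical equivalence. The identity of $t(M)$ is thus homotopic to a numerically trivial endomorphism, which is nilpotent by (3). Hence $t(M)=0$, and $M=0$ because $t$ is conservative (\cite[Theorem 3.3.1]{Bon1}).
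\endproof

\subsection{Chow motives over a base}\

Let $S$ be a quasi-projective complex variety. By \cite{Jin} we identify $CHM(S)$ with $Chow(S)$. We write $\rho$ for the Betti realization, which commutes with the six functors (\cite{Ayo1}). We say that a complex has \emph{type} $(Z,n)$ if it has the form $IC_Z(\mathcal{L})[-n]$, where $Z\subset S$ is closed and irreducible and $\mathcal{L}$ is a local system on a dense open subset of $Z$.

Recall that if $i$ is a closed immersion and $M$ has weight zero, then $i^!M$ has weights $\geqslant0$ and $i^*M$ has weights $\leqslant0$. There are no non-zero maps from weights $\leqslant0$ to weights $\geqslant1$. By localization, a morphism between Chow motives on an open subset of $S$ therefore extends to any given extensions of its source and target.

\begin{theorem}
\label{thm_CH}
Let $M\in CHM(S)$.
\begin{enumerate}
\item Assume $(Cl_H)$ over $\CC$ for Betti cohomology. Then there are endomorphisms $e_{Z,n}$ of $M$, almost all zero, whose realizations are orthogonal projectors with sum $1$ and with images of type $(Z,n)$.
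\item Assume $(Ev)$ over $\CC$, and that complex Chow motives are Schur-finite. Then $M=\bigoplus M_{Z,n}$ in $CHM(S)$, with $\rho(M_{Z,n})$ of type $(Z,n)$. The summands are unique up to isomorphism.
\end{enumerate}
\end{theorem}

The passage from the standard conjectures to a statement like (1) goes back to \cite{CH}, and the use of nilpotence in (2) follows \cite{Wil}. We give the proof for completeness.

\proof
In both cases the standard conjectures hold over $\CC$, by Corollary~\ref{cor_standard}. In case (2), Voevodsky's conjecture holds as well, by Theorem~\ref{thm_nil}. These statements then hold over every finitely generated extension of $\CC$, because its algebraic closure is isomorphic to $\CC$.

(1) The image $B$ of $\End(M)$ in $\End(\rho(M))$ is a finite-dimensional algebra. Let $e\in B$ be a primitive idempotent, $\tilde e\in\End(M)$ a lift, and $K$ the image of $e$. It suffices to show that $K$ has a single type. By \cite{BBD}, $K$ is a sum of shifted simple perverse sheaves. Let $i:Z\to S$ be the support of any one of them.

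Over a smooth dense open subset $Z^\circ$ of $Z$, choose weight triangles
$$
P\to i^!M\to C,\qquad C'\to i^*M\to Q,
$$
with $P$ and $Q$ of weight zero, $C$ of weights $\geqslant1$ and $C'$ of weights $\leqslant-1$. We construct them at the generic point and spread them out. After shrinking $Z^\circ$, we may thus assume that $P$ and $Q$ are sums of twisted motives of smooth projective $Z^\circ$-schemes, and that the fibers of $C$ and $C'$ satisfy the same weight bounds. Let $\varphi:i^!M\to i^*M$ be the composite of $i^!\tilde e$ with the canonical map, and let $g:P\to Q$ be the induced morphism.

Let $z\in Z^\circ$ be a general closed point. Since $K$ has a summand with support $Z$, the map $H^m(\varphi_z)$ is non-zero for some $m$. It is a morphism of mixed Hodge structures (\cite{Hub}) whose source has weights $\geqslant m$ and whose target has weights $\leqslant m$. By strictness, its image is pure of weight $m$ and is the image of the subspace $W_m$ of the source. This subspace comes from $H^m(P_z)$, and the kernel of the map to $H^m(Q_z)$ has weights $<m$. Hence $g$ is not homologically trivial.

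By the standard conjectures over $\CC(Z)$, there is a morphism $\gamma:Q\to P$ at the generic point with $\tr(g\gamma)\neq0$. Composing with a K\"unneth projector, we may assume that $\gamma$ acts in only one cohomological degree. Shrink $Z^\circ$ so that $\gamma$ is defined on it.

By resolution of singularities, extend $P$ and $Q$ to objects of $Chow(Z)$. Then extend $\gamma$ and the adjoint maps $\alpha:i_*P\to M$ and $\beta:M\to i_*Q$. Over $Z^\circ$ we have $\beta\tilde e\alpha\gamma=g\gamma$, so $\rho(\beta)\,e\,\rho(\alpha\gamma)$ is not nilpotent. Hence neither is
$$
e\,\rho(\alpha\gamma\beta)\,e\in eBe.
$$
The algebra $eBe$ is local, so this element is invertible. Therefore the identity of $K$ factors through $\rho(i_*\gamma)$. It follows that $K$ is supported on $Z$, and has cohomology in one degree only over $Z^\circ$. As $Z$ was the support of an arbitrary simple summand, $K$ has a single type.

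(2) We show that every endomorphism $v$ of a Chow motive $M$ over $S$ with $\rho(v)=0$ is nilpotent, by noetherian induction on $S$. At the generic points of $S$ it is smash-nilpotent, hence nilpotent. So some power $v^n$ vanishes on a dense open subset, with complement $i:Z\to S$. Then $v^n$ factors through $i_*i^!M$.

Take a weight triangle $P\to i^!M\to C$ over $Z$ as above. Since $\Hom(M,i_*C)=0$, we can write $v^n=\alpha\beta$ with $\beta:M\to i_*P$ and $\alpha:i_*P\to M$. The endomorphism $\beta v\alpha$ of $P$ has zero realization, so $(\beta v\alpha)^m=0$ for some $m$ by induction. Thus
$$
v^{(n+1)m+n}=\alpha(\beta v\alpha)^m\beta=0.
$$

The kernel of $\End(M)\to B$ is therefore a nil ideal, and a decomposition of $1\in B$ into primitive orthogonal idempotents lifts to $\End(M)$. The corresponding summands of $M$ have local endomorphism rings, and each has a single type by the proof of (1). Grouping them by type gives the $M_{Z,n}$. Uniqueness follows from the Krull-Schmidt theorem.
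\endproof

\section{Lemmas}
\label{sec_lemmas}

\subsection{On Lemma~\ref{closed_orbit}}\

Let $D$ be the image of the homomorphism $\cO(W)\to\cO(\GG)$ given by $g\mapsto gy$. It is a finitely generated superalgebra with an action of $\GG$. Its quotient by the nilradical is the image of $\cO(W)$ in $\cO(\GG_0)$. So the closed points of its spectrum form the closure of $\GG_0y$, which is $\GG_0y$ by assumption.

Let $\cE$ be the abelian category of finitely generated $D$-modules with a compatible rational action of $\GG$, on which $\epsilon$ acts by parity.

\begin{lemma}
\label{locally_free}
Every object $F$ of $\cE$ is locally free of constant rank.
\end{lemma}

\proof
The group $\GG_0$ is transitive on closed points, so it suffices to show that $F_\fm$ is free, where $\fm$ is the ideal of $y$. Choose a minimal set of homogeneous generators of $F_\fm$. It gives a surjection $F'\to F_\fm$ from a free module with basis $(e_a)$, with kernel $F''\subset\fm F'$. Let $J\subset\fm D_\fm$ be the ideal generated by the coordinates of the elements of $F''$.

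A homogeneous element $\xi\in\mathfrak{gl}(V)$ acts by compatible derivations on $D_\fm$ and $F_\fm$. Lift this action to $F'$ by choosing the $\xi(e_a)$. The lift preserves $F''$. If $\sum c_ae_a\in F''$, then
$$
\sum\xi(c_a)e_a+\sum\pm c_a\,\xi(e_a)\in F'',
$$
and so $\xi(c_a)\in J$. Thus $J$ is stable under $\mathfrak{gl}(V)$.

The algebra $\cO(\GG)$ is an exterior algebra over the domain $\cO(\GG_0)$. Hence $D_\fm$ embeds in the local ring of $\GG$ at the identity. An element of $J$ is a germ whose iterated derivatives all vanish at the identity, so it is zero. Therefore $J=0$ and $F''=0$.
\endproof

\noindent
\textit{Proof of Lemma~\ref{closed_orbit}.}
By Lemma~\ref{locally_free}, $\cE$ is rigid, and the fiber at $y$ is an exact and faithful tensor functor to super vector spaces. Moreover $\End(\one)=D^\GG=E$. By Tannakian reconstruction (\cite[8.19]{Del1}), this functor identifies $\cE$ with $\Rep(G)$, where $G$ is its supergroup of tensor automorphisms.

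The functor $D\otimes-:\Rep(\GG)\to\cE$ gives a homomorphism $G\to\GG$. It is a closed immersion, because every object of $\cE$ is a quotient of an object in the image. The identity map of $W(V)$ is a covariant. It gives a morphism $D\to D\otimes W(V)$ with fiber $y$, so $G$ fixes $y$. Conversely, the stabilizer of $y$ in $\GG_0$ acts on the fibers at $y$ of all objects of $\cE$. Hence $G_0$ is this stabilizer. It is reductive by Matsushima's theorem (\cite{Mat}), since the orbit is affine.

For the second assertion, duality and passage to summands reduce us to the case $P=\one$ and $Q=U(M)$. Then $r$ is the fiber of an element $\tilde r\in(D\otimes U(V))^\GG$. By Recall~\ref{recall_GL}~(\ref{projective}), the invariant element
$$
\id_\Pi\otimes\,\tilde r\in\Pi\otimes\Pi^\vee\otimes D\otimes U(V)
$$
lifts to an invariant element of $\Pi\otimes\Pi^\vee\otimes\cO(W)\otimes U(V)$. This is a covariant with values in a summand of a tensor space. So $\id_\Pi\otimes r=\Phi(y)=\omega(\Phi(x))$ for some $\Phi$.
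\endproof

\subsection{On Lemma~\ref{anisotropic}}\

\noindent
\textit{Proof of Lemma~\ref{anisotropic}.}
Choose a maximal torus of $G_0$ containing the image of $\tau$, and let $\alpha$ be one of its weights on $\fg_1$. Then $\alpha\neq0$, because $\epsilon$ acts on $\fg_1$ by $-1$. The quadratic map $d\mapsto[d,d]$ sends the $\alpha$-weight space of $\fg_1$ to the $2\alpha$-weight space of $\fg_0$, which has dimension at most one. By assumption it vanishes only at the origin. Hence $\alpha$ has multiplicity one and $2\alpha$ is a root.

A root whose half is a weight is a long root of a simple factor $\mathfrak{sp}(2n)$, with $n\geqslant1$. Looking at highest weights, we see that $\fg_1$ is the sum of the standard representations $V_j$ of certain distinct factors $\mathfrak{sp}(2n_j)$. For $j\neq l$ the irreducible module $V_j\otimes V_l$ does not occur in $\fg_0$, so $[V_j,V_l]=0$. The bracket on the irreducible module $\mathrm{Sym}^2V_j$ is non-zero, so it is an isomorphism onto $\mathfrak{sp}(2n_j)$. Thus $\fg$ is the product of the algebras $\mathfrak{osp}(1|2n_j)$ and of a reductive Lie algebra.

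Finite-dimensional representations of $\mathfrak{osp}(1|2n)$ are completely reducible (\cite{DH}). The center of $\fg_0$ acts semisimply on rational representations, and $G$ has finitely many components. Therefore $\Rep(G)$ is semisimple.
\endproof

\subsection{On Lemma~\ref{existence}}\

\noindent
\textit{Proof of Lemma~\ref{existence}.}
By Recall~\ref{recall_GL}~(\ref{hook}), a Schur-finite object has only finitely many possible dimensions in $\ZZ/2$-graded realizations. In view of Remark~\ref{limit}, it suffices to find a realization over $E$ when $\cC$ is generated by a pair $(M,x)$. We may assume that $N$ is a tensor space, and write $f=\Psi(x)$.

Divide $\cC$ by the tensor ideal of morphisms $g$ such that $g\otimes f^{\otimes n}=0$ for some $n$. This ideal is proper, and in the quotient $g\otimes f^{\otimes n}=0$ implies $g=0$. The kernel of $\cF\to\cC$ is proper, and it is non-zero because $M$ is Schur-finite. By Recall~\ref{recall_GL}~(\ref{ideals}), it is the kernel of $\cF\to\Rep(\GG)$ for some $V$ of dimension $p|q$. In particular $S_\lambda M\neq0$ for the rectangle $\lambda$ of Recall~\ref{recall_GL}~(\ref{projective}). Moreover, by Recall~\ref{recall_GL}~(\ref{FFT}), each covariant $\phi$ of $V$ has a well-defined value $\phi(x)$ in $\cC$, compatibly with products and contractions.

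Let $J\subset\cO(W)$ be the ideal generated by the coordinates of all covariants with $\phi(x)=0$. Finitely many of them suffice, say $\phi_j$ of type $U_j$. Every even vector $y$ at which $J$ vanishes defines a realization, by $\Phi(x)\mapsto\Phi(y)$. Suppose that all these realizations kill $f$. By the Nullstellensatz, the coordinates of $\Psi^{\otimes n}$ lie in $J$ for large $n$.

The $\phi_j$ give an equivariant surjection
$$
\bigoplus_j\cO(W)\otimes U_j(V)^\vee\to J.
$$
Tensor it with $\Pi\otimes\Pi^\vee\otimes N(V)^{\otimes n}$ and take invariants. By Recall~\ref{recall_GL}~(\ref{projective}) the result is still surjective. So $\id_\Pi\otimes\Psi^{\otimes n}$ is a sum of contractions of the $\phi_j$ with other covariants. Evaluating at $x$ gives $\id_{S_\lambda M}\otimes f^{\otimes n}=0$, and hence $S_\lambda M=0$. This is a contradiction.
\endproof

\end{document}
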